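\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{notat}{Notation}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Tagged Particle and Current CLTs\\ for the Long Range Riesz Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove CLTs for a tagged particle and for the current in the infinite system of Brownian particles on the line that repel with force $|x|^{-s-1}$. For $0<s<1$ and every temperature, the equilibrium limit is a fractional Brownian motion of Hurst index $s/(2+2s)$, as predicted by Dandekar, Krapivsky and Mallick. The convergence is uniform in time and in the label of the particle. We also obtain the limit for the gas started on a lattice, the logarithmic correction at $s=1$, and the CLT for Dyson's model, $s=0$, at every $\beta>1$.
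\end{abstract}

\section{Introduction}

Let $0\le s\le1$ and $\beta>0$, with $\beta>1$ if $s=0$. Put $\sigma^2=2/\beta$ and $F(x)=x^{-s-1}$ for $x>0$, and let $\{B_i:i\in\Z\}$ be independent standard Brownian motions. The Riesz gas is the system
\begin{equation}\label{sde}
dx_i=b_i\,dt+\sigma\,dB_i,\qquad b_i=\sum_{k\ge1}\bigl[F(x_i-x_{i-k})-F(x_{i+k}-x_i)\bigr].
\end{equation}
A solution is a family of continuous processes, with $x_i(t)\le x_{i+1}(t)$ and $x_0(0)=0$, satisfying the integrated form of (\ref{sde}). We work at density one and write
\[
u_i=x_i-i,\qquad g_i=x_{i+1}-x_i,\qquad D_k(i)=x_{i+k}-x_i .
\]
The counting function
\[
\cN(t,y)=\sup\{i:x_i(t)\le y\}
\]
plays the part of a time dependent empirical distribution function, and $i\mapsto x_i(t)$ is its quantile function. The tagged particle is $x_0(t)$. The current $J(t)=-\cN(t,0)$ is the net number of particles that have crossed the origin from left to right.

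We study two kinds of solutions. Let $U(x)=x^{-s}/s$ if $s>0$, and $U(x)=-\log x$ if $s=0$. On the simplex of positive $N$-periodic gap sequences with $g_1+\dots+g_N=N$, let $\mu_N$ have density proportional to $e^{-\beta\cH_N}$, where
\[
\cH_N=\sum_{k\ge1}\sum_{i=1}^N\bigl[U(D_k(i))-U(k)\bigr].
\]
This is the gap law of the circular Riesz gas, which for $s=0$ is the circular $\beta$-ensemble. Let $\mu$ be any weak limit point of $\{\mu_N\}$. An \emph{equilibrium solution} is a solution on $t\in\R$, driven by two-sided Brownian motions, whose gap sequence has law $\mu$ at each time. A \emph{lattice solution} is a solution on $t\ge0$ such that $x_i(0)=i$, the law of $(u_i,B_i)_{i\in\Z}$ is shift invariant, and all moments of $g_0(t)$ and $1/g_0(t)$ are locally bounded in $t$. We construct both kinds below, the second for $s>0$.

When order is maintained by a short range mechanism, a tagged particle typically fluctuates on the scale $t^{1/4}$; see \cite{harris,arratia,ps}. For Dyson's model Spohn \cite{spohn} found a variance of order $\log t$. Between these lies the range $0<s<1$. Using fluctuating hydrodynamics, Dandekar, Krapivsky and Mallick \cite{dkm} predicted that there $x_0(t)$ and $J(t)$ are of order $t^H$, with
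\[
H=\frac{s}{2(1+s)},
\]
and that the tagged particle has the two-time correlations of a fractional Brownian motion. Touzo, Le Doussal and Schehr \cite{tls} obtained such laws by linearizing the dynamics at weak noise. Neither argument is a proof, and to our knowledge not even the exponent has been established for any $s\in(0,1]$. The closest rigorous results are those of Boursier \cite{boursier}, who proved CLTs at a single time for the circular gas with $0<s<1$, and of Osada and Suzuki \cite{os}, who recently proved the tagged particle and current CLTs for $s=0$ and $\beta=2$. Here we prove the prediction for all $0<s<1$ and $\beta>0$, and we also treat the endpoints $s=0$ and $s=1$.

Our point of view comes from Kuelbs and Zinn \cite{kz}. They regard the ordered values of time dependent data as a single process indexed by time and level, and connect it to the empirical process by a version of Vervaat's lemma \cite{vervaat} that is uniform in time. For independent paths the empirical process is the accessible side. For the Riesz gas it is the quantile side, because the energy is convex in the ordered positions. We therefore prove a uniform CLT for the quantiles first, and invert it to reach the counting function and the current.

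Section 2 contains the inversion lemmas. In section 3 we couple the equilibrium gas with a Gaussian harmonic chain. The error is of smaller order than the fluctuations, and for $s<\frac12$ it is bounded at all times and labels. The use of the Brascamp--Lieb inequality in ordered coordinates is familiar from \cite{bey,boursier}. Section 4 derives the equilibrium CLTs, and section 5 treats the lattice start, where the limit is different. We do not treat the short range case $s>1$.

\section{Inverting the Quantile Process}

In this section $x_i(t)$ is any family that is nondecreasing in $i$. The first lemma is a quantitative form of the Vervaat lemma in \cite{kz}.

\begin{lem}\label{verv}
Let $E$ be a set of times, $A,M\ge0$, and $I=\{i:|i|\le A+M+2\}$. Assume $|u_i(t)|\le M$ for $t\in E$, $i\in I$, and let
\[
\omega=\sup\{|u_i(t)-u_j(t)|:t\in E,\ i,j\in I,\ |i-j|\le M+2\}.
\]
Then
\[
\sup_{t\in E,\ |y|\le A}|\cN(t,y)-y+u_{\lfloor y\rfloor}(t)|\le1+\omega .
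\]
\end{lem}

\begin{proof}
We have $x_{\lfloor y-M\rfloor}\le y<x_{\lfloor y+M\rfloor+1}$. Hence $m=\cN(t,y)$ and $m+1$ belong to $I$ and are within $M+2$ of $\lfloor y\rfloor$. By the definition of $m$,
\begin{equation}\label{sandwich}
m+u_m\le y<m+1+u_{m+1}.
\end{equation}
Replacing $u_m$ and $u_{m+1}$ by $u_{\lfloor y\rfloor}$ costs at most $\omega$.
\end{proof}

For variances we need inversion at a fixed time.

\begin{lem}\label{fixed}
Fix $t$.

(i) If $\|u_j(t)-u_0(t)\|_8\le C_0|j|^{1/2}$ for all $j$, then
$\|J(t)-x_0(t)\|_2\le C(1+\|x_0(t)\|_2^{2/3})$, where $C$ depends only on $C_0$.

(ii) If the law of $u_j(t)$ does not depend on $j$, then $J(t)$ has the law of $\lceil x_0(t)\rceil$.
\end{lem}

\begin{proof}
(i) Let $K=\sup_{j\ne0}|u_j-u_0|/|j|^{2/3}$. Then $\E K^8\le C_0^8\sum_{j\ne0}|j|^{-4/3}$. By (\ref{sandwich}) with $y=0$,
\[
|J-x_0|\le1+K(|J|+1)^{2/3}.
\]
It follows that $|J|+1\le\max(2|x_0|+4,8K^3)$, and therefore $|J-x_0|\le C(1+K^3+K|x_0|^{2/3})$. Now apply H\"older's inequality.

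(ii) For each integer $m$, $P(\cN(t,0)\ge m)=P(u_m\le-m)=P(\lfloor-x_0\rfloor\ge m)$.
\end{proof}

\section{A Gaussian Approximation in Equilibrium}

\begin{notat}
Constants $c,C$ depend only on $s$, $\beta$ and the orders of the moments involved, unless other fixed parameters are in view. We write $\|\cdot\|_p$ for the $L_p$ norm of a random variable. For sequences, $\|a\|$ is the $\ell_2$ norm, $\langle a,a'\rangle=\sum_ja_ja'_j$, and $\hat a(\xi)=\sum_ja_je^{\mathrm{i}j\xi}$ for $|\xi|\le\pi$. We call $p$ \emph{admissible} if $p\in\{2,4,8,\dots\}$ when $s>0$, and if $p=2$ when $s=0$.
\end{notat}

\subsection{Estimates for the Gibbs measure}

The first lemma uses a classical sign change criterion for the convex order; see \cite{whitt}.

\begin{lem}\label{mom}
Let $p\ge1$ or $p<0$, with $p>-\beta-1$ if $s=0$. Then $\E(D_k(0)/k)^p\le C$ under $\mu_N$, for all $N\ge2$ and $k\ge1$.
\end{lem}

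\begin{proof}
The function $\cH_N-U(g_0)$ is convex. By Pr\'ekopa's theorem, the density $m$ of $g_0$ is $e^{-\beta U}$ times a log-concave function. Its mean is one by symmetry. Choose $\theta>0$ so that the probability density $m_0$ proportional to $e^{-\beta U(x)-\theta x}$ on $(0,\infty)$ also has mean one.

Since $m/m_0$ is log-concave and vanishes beyond $N$, the set $\{m\ge m_0\}$ is a bounded interval, with endpoints $a<a'$. Moreover $a>0$, for otherwise $\int(x-a')(m-m_0)\,dx<0$, although the means agree. Let $\ell$ be the affine function that equals $x^p$ at $a$ and $a'$. Convexity gives $(x^p-\ell)(m-m_0)\le0$, so $\E g_0^p\le\int x^pm_0\,dx<\infty$. Jensen's inequality gives the result for general $k$.
\end{proof}

Thus $\{\mu_N\}$ is tight on $(0,\infty)^{\Z}$. Each limit point $\mu$ is shift invariant, has mean gap one, and satisfies Lemma \ref{mom}.

\begin{lem}\label{bl}
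Let $p\in\{2,4,8,\dots\}$, let $\Phi\in L_p(\mu_N)$ be a smooth function of $N$ consecutive gaps, and put $Q(\Phi)=\sum_jg_j^{s+2}(\partial\Phi/\partial g_j)^2$. Then
\[
\|\Phi-\E\Phi\|_p\le C\|Q(\Phi)^{1/2}\|_p .
\]
\end{lem}

\begin{proof}
The Brascamp--Lieb inequality \cite{bl} says that under a density $e^{-V}$, with $V$ smooth and with positive definite Hessian on a convex domain, $\Var\Phi\le\E\langle(\nabla^2V)^{-1}\nabla\Phi,\nabla\Phi\rangle$. Keeping only the terms with $k=1$, the Hessian of $\cH_N$ on the simplex dominates the diagonal form with entries $(s+1)g_j^{-s-2}$. This gives the case $p=2$. If $\E\Phi=0$, applying that case to $\Phi^{p/2}$ yields
\[
\|\Phi\|_p^p\le\|\Phi\|_{p/2}^p+C\|\Phi\|_p^{p-2}\|Q(\Phi)^{1/2}\|_p^2,
\]
and the lemma follows by induction.
\end{proof}

Taking $\Phi$ linear we obtain, for every $p<\infty$,
\begin{equation}\label{lin}
\Bigl\|\sum_ja_j(g_j-1)\Bigr\|_p\le C\|a\|,\qquad\|D_k(0)-k\|_p\le Ck^{1/2}.
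\end{equation}
This holds under $\mu_N$, with $a$ supported in one period, and hence under $\mu$. Write $X_k=D_k(0)/k$. By (\ref{lin}), $P(X_k<\frac12)$ decays faster than any power of $k$. Lemma \ref{mom} and H\"older's inequality then give, for admissible $p$ and every $m$,
\begin{equation}\label{small}
\|X_k^{-s-1}I\{X_k<\tfrac12\}\|_p\le C_mk^{-m}.
\end{equation}
For $s=0$ this uses $\beta>1$.

We now linearize the drift. Put $c_k=(s+1)k^{-s-2}$ and $G(x)=F(x)-1+(s+1)(x-1)$, and define
\[
G_k(i)=k^{-s-1}G(D_k(i)/k),\qquad R_i=\sum_{k\ge1}[G_k(i-k)-G_k(i)],
\]
\[
(\cL u)_i=\sum_{k\ge1}c_k(2u_i-u_{i+k}-u_{i-k}).
\]
Since $F(D_k(i))=F(k)-c_k(u_{i+k}-u_i)+G_k(i)$, we have
\begin{equation}\label{split}
b=-\cL u+R.
\end{equation}
By (\ref{lin}) and (\ref{small}), for admissible $p$, under $\mu_N$ and under $\mu$,
\begin{equation}\label{drift}
\|G_k(0)\|_p\le Ck^{-s-2},\qquad\|F(D_k(0))-F(k)\|_p\le Ck^{-s-3/2},\qquad\|b_0\|_p\le C .
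\end{equation}

The remainder $R_i$ is not small. The next lemma shows that it is small when tested against a slowly varying sequence.

\begin{lem}\label{rem}
Let $p$ be admissible and $0<\gamma\le\frac12$. Assume that under $\mu$ we have $\|D_k(0)-k\|_{2p}\le Ck^\gamma$ for all $k$. Then for $\psi\in\ell_1$,
\[
\|\langle\psi,R\rangle\|_p\le C\sum_{k\ge1}k^{\gamma-s-2}\|\psi_{\cdot+k}-\psi\| .
\]
\end{lem}

\begin{proof}
Let $0\le j<k$. On $\{X_k\ge\frac12\}$ we have $|G'(X_k)|\le C|X_k-1|$. On the complement, $g_j\le kX_k$ gives $g_j^{1+s/2}|G'(X_k)|\le Ck^{1+s/2}X_k^{-s-1}$. By H\"older's inequality and (\ref{small}),
\[
\|g_j^{1+s/2}G'(X_k)\|_p\le Ck^{\gamma-1}.
\]
Let $a$ have finite support and put $\Phi=\sum_ia_iG_k(i)$. Lemma \ref{bl} for this $\Phi$ passes to $\mu$, since Lemma \ref{mom} makes both sides uniformly integrable. Minkowski's and Young's inequalities give
\[
\|Q(\Phi)^{1/2}\|_p^2\le C\sum_j\Bigl(k^{\gamma-s-3}\sum_{j-k<i\le j}|a_i|\Bigr)^2\le Ck^{2(\gamma-s-2)}\|a\|^2 .
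\]
Hence $\|\Phi-\E\Phi\|_p\le Ck^{\gamma-s-2}\|a\|$, and by (\ref{drift}) this extends to $a\in\ell_1$. Finally
\[
\langle\psi,R\rangle=\sum_{k\ge1}\sum_i(\psi_{i+k}-\psi_i)G_k(i),
\]
and each inner sum has mean zero by shift invariance.
\end{proof}

\begin{prop}\label{exist}
For each limit point $\mu$ an equilibrium solution exists.
\end{prop}

\begin{proof}
Consider (\ref{sde}) with $x_{i+N}=x_i+N$ and $B_{i+N}=B_i$. Then $b_i=-\partial\cH_N/\partial x_i$. The gap process killed at the first collision is symmetric with respect to $\mu_N$, so when it is started from $\mu_N$ its law at each time is dominated by $\mu_N$. By Lemma \ref{mom}, $\cH_N$, $|\nabla\cH_N|^2$ and $\Delta\cH_N$ are $\mu_N$-integrable. It\^o's formula shows that $\cH_N$ stays bounded on bounded time intervals. Since $\cH_N$ blows up at a collision, none occurs, and $\mu_N$ is invariant.

Take the stationary version on $t\in\R$, translated so that $x_0(0)=0$. The bound $\|b_0\|_2\le C$ makes the laws of $(x,B)$ tight. Pass to a limit along a subsequence on which $\mu_N\to\mu$. By (\ref{drift}), each term of the drift is uniformly integrable, and the terms with $k>K$ contribute at most $CK^{-1/2}$ in $L_2$. The limit therefore satisfies (\ref{sde}).
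\end{proof}

\subsection{Comparison with the harmonic chain}

Let $q_t=e^{-t\cL}\delta_0$ for $t\ge0$, and $q_t=0$ for $t<0$. For $t\ge0$ this is a symmetric compound Poisson law with a finite moment of order $\frac12$, and $\hat q_t=e^{-t\lambda}$, where
\[
\lambda(\xi)=2\sum_{k\ge1}c_k(1-\cos k\xi).
\]
As $\xi\to0$, we have $\lambda(\xi)\sim2\xi^2\log(1/|\xi|)$ if $s=1$, while for $s<1$
\[
\lambda(\xi)\sim\kappa|\xi|^{1+s},\qquad\kappa=2\int_0^\infty\frac{\sin y}{y^{1+s}}\,dy=\frac{\pi}{\Gamma(1+s)\cos(\pi s/2)} .
\]
The length scale associated with time $t$ is
\[
L(t)=(1+\kappa t)^{1/(1+s)}\ \text{ if }s<1,\qquad L(t)=(1+t\log(e+t))^{1/2}\ \text{ if }s=1 .
\]
Indeed $(1+t)\lambda(1/L(t))$ is bounded above and below. Also $\lambda(\xi)/|\xi|$ is comparable to a nondecreasing function of $|\xi|$. Considering separately $|\xi|\le1/L(t)$ and $|\xi|>1/L(t)$, we obtain
\begin{equation}\label{symbol}
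1-e^{-t\lambda(\xi)}\le CL(t)|\xi|,\qquad e^{-t\lambda(\xi)}\le Ce^{-cL(t)|\xi|}.
\end{equation}

For $n\ge1$, the sizes of the fluctuation and of the error at distance $n$ will be
\[
v(n)=\begin{cases}(\log2n)^{1/2},&s=0,\\ n^{s/2},&0<s<1,\\ (n/\log2n)^{1/2},&s=1,\end{cases}
\qquad
r(n)=\begin{cases}1,&s<\frac12,\\ \log2n,&s=\frac12,\\ n^{s-1/2},&\frac12<s<1,\\ n^{1/2}/\log2n,&s=1.\end{cases}
\]
In every case $r(n)=o(v(n))$.

Fix an equilibrium solution. By (\ref{lin}) and (\ref{drift}), the norm $\sup_j\|u_j(t)\|_2/(1+|j|)^{1/2}$ is locally bounded in $t$. The operator $\cL$ is bounded for this norm, because $\sum c_kk^{1/2}<\infty$. Hence (\ref{sde}) and (\ref{split}) may be solved by iteration, and for $t'\le t$
\begin{equation}\label{duh}
u(t)=q_{t-t'}*u(t')+\sigma\int_{t'}^tq_{t-\tau}*dB(\tau)+\int_{t'}^tq_{t-\tau}*R(\tau)\,d\tau .
\end{equation}

\begin{lem}\label{rep}
Let $p$ be admissible and $n\ge1$. Let $\varphi$ satisfy $\sum\varphi_j=0$, $\sum|\varphi_j||j|^{1/2}<\infty$, and $|\hat\varphi(\xi)|\le A\min(1,n|\xi|)$. Then
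\begin{equation}\label{past}
\langle\varphi,u(t)\rangle=\sigma\int_{-\infty}^t\langle q_{t-\tau}*\varphi,dB(\tau)\rangle+\int_{-\infty}^t\langle q_{t-\tau}*\varphi,R(\tau)\rangle\,d\tau,
\end{equation}
and the $L_p$ norms of the two terms are at most $CAv(n)$ and $CAr(n)$. Furthermore, each coordinate of the last two terms in (\ref{duh}) has $L_p$ norm at most $Cv(L(t-t'))$ and $Cr(L(t-t'))$, respectively.
\end{lem}

\begin{proof}
Let $\rho\ge0$, $\ell=L(\rho)$ and $\psi=q_\rho*\varphi$. By Plancherel's identity and (\ref{symbol}),
\begin{align*}
\|\psi\|&\le CA\min(1,n/\ell)\,\ell^{-1/2},\\
\|\psi_{\cdot+k}-\psi\|&\le CA\min(1,n/\ell)\min(1,k/\ell)\,\ell^{-1/2}.
\end{align*}
The tail sums $\Psi_m=\sum_{j>m}\psi_j$ satisfy $|\hat\Psi|\le CAne^{-\rho\lambda}$. Summation by parts and (\ref{lin}) give
\[
\|\langle\psi,u(t-\rho)\rangle\|_2\le C\|\Psi\|\le CAn\ell^{-1/2}.
\]
Thus the first term of (\ref{duh}), paired with $\varphi$, tends to zero as $t'\to-\infty$. This proves (\ref{past}), once the integrals are shown to converge.

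We change variables from $\rho$ to $\ell$. Then $d\rho\le C\,d\nu(\ell)$, where $d\nu=\ell^s\,d\ell$ if $s<1$ and $d\nu=\ell\,d\ell/\log2\ell$ if $s=1$. The first term of (\ref{past}) is Gaussian, with variance at most
\begin{equation}\label{I1}
CA^2\int_1^\infty\min(1,n/\ell)^2\,\ell^{-1}\,d\nu(\ell)\le CA^2v(n)^2 .
\end{equation}
By Lemma \ref{rem} and Minkowski's inequality, the second has $L_p$ norm at most
\begin{equation}\label{I2}
CA\int_1^\infty\min(1,n/\ell)\,\ell^{-3/2}\,S(\ell)\,d\nu(\ell),\qquad S(\ell)=\sum_{1\le k\le\ell}k^{\gamma-s-1}.
\end{equation}
By (\ref{lin}) we may always take $\gamma=\frac12$. If $s>\frac12$, then $S$ is bounded, and (\ref{I2}) is at most $CAr(n)$.

If $s\le\frac12$, then $S(\ell)\le C\ell^{1/2-s}\log2\ell$, and (\ref{I2}) is at most $CA\log^22n$. We use this preliminary bound with $p=2$, $\varphi=\delta_k-\delta_0$ and $n=k$, and obtain
\[
\|D_k(0)-k\|_2\le C(v(k)+\log^22k)\le Ck^{1/3}.
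\]
Interpolating with the $L_{4p}$ bound in (\ref{lin}) shows that Lemma \ref{rem} applies with some $\gamma<\frac12$. For $s=\frac12$, the function $S$ is now bounded, and (\ref{I2}) is at most $CA\log2n$. For $s<\frac12$ we may assume $\gamma>s$, and (\ref{I2}) is at most $CA\int_1^\infty\ell^{\gamma-3/2}d\ell\le CA$.

For the last assertion, take $\psi=q_\rho$ with $\rho\le t-t'$. The same estimates hold with $A\min(1,n/\ell)$ replaced by one. They lead to the parts of (\ref{I1}) and (\ref{I2}) with $\ell\le n=L(t-t')$.
\end{proof}

The stationary harmonic chain driven by the same Brownian motions is
\[
Z_i(t)=\sigma\sum_j\int_{\R}\bigl[q_{t-\tau}(j-i)-q_{-\tau}(j)\bigr]\,dB_j(\tau).
\]
It is centered Gaussian, $Z_0(0)=0$, and Plancherel's identity gives
\begin{equation}\label{cov}
\E(Z_i(t)-Z_{i'}(t'))^2=\frac1{\pi\beta}\int_{-\pi}^{\pi}\frac{1-e^{-|t-t'|\lambda(\xi)}\cos((i-i')\xi)}{\lambda(\xi)}\,d\xi .
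\end{equation}

\begin{thm}\label{main}
Consider any equilibrium solution, and let $p$ be admissible. For $t,t'\in\R$ and $i,i'\in\Z$, put $n=|i-i'|+L(|t-t'|)$. Then $\|Z_i(t)-Z_{i'}(t')\|_p\le Cv(n)$, and
\[
\bigl\|(u_i(t)-u_{i'}(t'))-(Z_i(t)-Z_{i'}(t'))\bigr\|_p\le Cr(n).
\]
\end{thm}

\begin{proof}
Assume $t'\le t$, and let $\varphi=q_{t-t'}(\cdot-i)-\delta_{i'}$. By (\ref{symbol}), $|\hat\varphi(\xi)|\le C\min(1,n|\xi|)$. By (\ref{duh}), $u_i(t)-u_{i'}(t')$ equals $\langle\varphi,u(t')\rangle$ plus the $i$th coordinates of the last two terms of (\ref{duh}). Expand $\langle\varphi,u(t')\rangle$ by (\ref{past}). The two stochastic integrals add up to $Z_i(t)-Z_{i'}(t')$, and Lemma \ref{rep} bounds all four terms.
\end{proof}

\section{Applications to Tagged Particle and Current CLTs}

For $0<s\le1$ put $a_T=(T/L(T))^{1/2}$. This is comparable to $v(L(T))$, so $r(L(T))=o(a_T)$. Let $W$ be the continuous centered Gaussian field on $\R^2$ with $W(0,0)=0$ and
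\[
\E(W(t,y)-W(t',y'))^2=\frac1{\pi\beta}\int_{\R}\frac{1-e^{-|t-t'||\eta|^{1+s}}\cos((y-y')\eta)}{|\eta|^{1+s}}\,d\eta .
\]
In particular, $W(\cdot,0)$ is a fractional Brownian motion:
\[
\E(W(t,0)-W(t',0))^2=\Lambda|t-t'|^{2H},\qquad\Lambda=\frac{2\,\Gamma(1/(1+s))}{\pi\beta s}.
\]

\begin{thm}\label{clt}
Let $0<s\le1$ and $\beta>0$, and consider any equilibrium solution. As $T\to\infty$,
\[
\Bigl(\frac{u_{\lfloor L(T)y\rfloor}(Tt)}{a_T},\ \frac{\cN(Tt,L(T)y)-L(T)y}{a_T}\Bigr)\Longrightarrow(W(t,y),-W(t,y))
\]
in $\ell_\infty([-K,K]^2)\times\ell_\infty([-K,K]^2)$, for every $K$. In particular, $x_0(T\cdot)/a_T$ and $J(T\cdot)/a_T$ converge jointly to the same fractional Brownian motion of index $H$. Moreover,
\[
\Var x_0(T)\sim\Var J(T)\sim
\begin{cases}
\Lambda\kappa^{-1/(1+s)}\,T^{s/(1+s)},&0<s<1,\\[1mm]
\dfrac2{\beta\sqrt\pi}\Bigl(\dfrac T{\log T}\Bigr)^{1/2},&s=1 .
\end{cases}
\]
\end{thm}

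\begin{proof}
Write $L=L(T)$ and substitute $\xi=\eta/L$ in (\ref{cov}). We have $T\lambda(\eta/L)\to|\eta|^{1+s}$, and $T\lambda(\eta/L)\ge c\min(\eta^2,|\eta|^{1+s/2})$ for $|\eta|\le\pi L$ and large $T$. By dominated convergence, the covariance of $Z_{\lfloor Ly\rfloor}(Tt)/a_T$ converges to that of $W$. Theorem \ref{main} then gives convergence of the finite dimensional distributions of the first component, and also $\Var x_0(T)\sim\Lambda a_T^2$. Lemma \ref{fixed}(i) applies by (\ref{lin}), and gives the same asymptotics for $\Var J(T)$.

For tightness, interpolate $u$ linearly in the label, and put $W_T(t,y)=u_{Ly}(Tt)/a_T$. Theorem \ref{main} gives $\|u_i(t)-u_{i'}(t')\|_p\le Cv(n)$. For $1\le n\le CL$ and $1\le\tau\le CT$,
\[
v(n)/a_T\le C(n/L)^{s/3},\qquad L(\tau)/L\le C(\tau/T)^{1/3}.
\]
Label differences smaller than one are controlled by the interpolation. For time differences $\tau\le1$, (\ref{sde}) and (\ref{drift}) give $\|u_i(t+\tau)-u_i(t)\|_p\le C\tau^{1/2}$. Together these bounds show that on each compact set, for every admissible $p$,
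\[
\|W_T(t,y)-W_T(t',y')\|_p\le C(|t-t'|+|y-y'|)^{s/9}.
\]
Since $p$ can be arbitrarily large, Kolmogorov's criterion gives $W_T\Rightarrow W$ locally uniformly. By equicontinuity the interpolation can then be removed.

Finally apply Lemma \ref{verv} with $E=[-KT,KT]$, $A=KL$ and $M=K'a_T$. Because $a_T/L\to0$, its hypothesis holds with probability close to one when $K'$ and $T$ are large. For the same reason, equicontinuity gives $\omega/a_T\to0$ in probability. Hence the sum of the two components tends to zero uniformly, in probability.
\end{proof}

The next theorem extends the CLTs of \cite{os} beyond $\beta=2$.

\begin{thm}\label{dyson}
Let $s=0$ and $\beta>1$, and consider any equilibrium solution. Then $\sup_t\|x_0(t)-Z_0(t)\|_2<\infty$, and as $T\to\infty$,
\[
\Var x_0(T)=\frac{2\log T}{\pi^2\beta}+O(\sqrt{\log T}),\qquad\Var J(T)\sim\frac{2\log T}{\pi^2\beta}.
\]
The finite dimensional distributions of $(x_0(Tt),J(Tt))/\sqrt{\log T}$, $t>0$, converge to those of $(\zeta_t-\zeta_0,\zeta_t-\zeta_0)$, where the $\zeta_t$, $t\ge0$, are independent $N(0,1/(\pi^2\beta))$ variables.
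\end{thm}

\begin{proof}
The first assertion is contained in Theorem \ref{main}. Here $\lambda(\xi)=\pi|\xi|-\xi^2/2$, so (\ref{cov}) gives
\[
\E(Z_0(t)-Z_0(t'))^2=\frac2{\pi^2\beta}\log(1+|t-t'|)+O(1).
\]
This proves the claims about $x_0$. By Lemma \ref{fixed}(i), $\|J(T)-x_0(T)\|_2=O((\log T)^{1/3})$, which proves the claims about $J$.
\end{proof}

\section{Additional CLTs for the Gas Started on the Lattice}

Throughout this section $0<s\le1$. When $x_i(0)=i$, the estimates for the Gibbs measure are no longer available. We compare the gas with an equilibrium solution driven by the same noise, an idea used for gradient interface models by Funaki and Spohn \cite{fs}. The monotonicity of the gap dynamics used below is related to that exploited by Tsai \cite{tsai} for Dyson's model. We need only crude moment bounds for the lattice solution.

\begin{lem}\label{crude}
The $N$-periodic system started from $x_i(0)=i$ has no collisions. For every even $p$, uniformly in $N\ge2$,
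\[
\E u_0(t)^p\le Ct^{p/2},\qquad\E g_0(t)^{p}+\E g_0(t)^{-p}\le C(1+t)^C .
\]
\end{lem}

\begin{proof}
Stop the process when some gap first reaches a small level. The stopped law is invariant under cyclic shifts. On the right sides of the differential inequalities below, all expectations are restricted to the event that the process has not yet stopped. The resulting bounds will not depend on the level, so they also exclude collisions.

Summing over one period, and using that $F$ decreases,
\[
\sum_iu_i^{p-1}b_i=\sum_k\sum_i(F(D_k(i))-F(k))(u_{i+k}^{p-1}-u_i^{p-1})\le0 .
\]
It\^o's formula gives $\frac d{dt}\E u_0^p\le C\E u_0^{p-2}$. This proves the first bound, and with it the bound on $\E g_0^p$.

For $\Theta(x)=x^{-p}$, summation by parts gives
\[
\sum_i\Theta'(g_i)(b_{i+1}-b_i)=\sum_k\sum_i\bigl(F(D_k(i))-F(D_k(i+1))\bigr)\bigl(\Theta'(g_i)-\Theta'(g_{i+k})\bigr).
\]
Every term is nonpositive, since $D_k(i)-D_k(i+1)=g_i-g_{i+k}$. Put $\phi_i=g_i^{-(p+s+2)/2}$. By the Cauchy--Schwarz inequality, the term with $k=1$ is at most $-c(\phi_{i+1}-\phi_i)^2$. Hence
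\[
\frac d{dt}\E g_0^{-p}\le-cA^2+C\|\phi_0\|_\alpha^\alpha,\qquad A=\|\phi_1-\phi_0\|_2,\quad\alpha=\frac{2(p+2)}{p+s+2}\in(1,2).
\]
Let $m$ be the least $j\ge0$ with $g_j\ge\frac12$. Then $\phi_0\le C+\sum_{j<m}|\phi_{j+1}-\phi_j|$. On $\{m>j\}$ we have $u_0-u_{j+1}>(j+1)/2$. By H\"older's inequality and the first bound, used with a high moment,
\[
\|\phi_0\|_\alpha\le C+A\sum_{j\ge0}P(m>j)^{1/\alpha-1/2}\le C+CA(1+t)^C .
\]
Since $\alpha<2$, it follows that $\frac d{dt}\E g_0^{-p}\le C(1+t)^C$.
\end{proof}

\begin{prop}\label{couple}
A lattice solution $x$ exists, the law of $(x,B)$ is unique, and the bounds of Lemma \ref{crude} hold for it. It can be realized together with an equilibrium solution $x'$, driven by the same Brownian motions, so that $(u_i,g_i',B_i)_{i\in\Z}$ is shift invariant in law.
\end{prop}

\begin{proof}
Drive the periodic system of Lemma \ref{crude} by the Brownian motions of the stationary periodic system. By Jensen's inequality, $\|F(D_k(0))\|_2\le C(1+t)^Ck^{-s-1}$, which is summable in $k$. We may therefore pass to a joint limit as in Proposition \ref{exist}.

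For uniqueness, take two lattice solutions $x$ and $\tilde x$, conditionally independent given $B$. Their joint law is shift invariant, and therefore
\[
\frac12\frac d{dt}\E(x_0-\tilde x_0)^2=\sum_k\E\bigl(F(D_k(0))-F(\tilde D_k(0))\bigr)\bigl(D_k(0)-\tilde D_k(0)\bigr)\le0 .
\]
Hence $x=\tilde x$.
\end{proof}

The point of the next inequality is that its right side does not involve $X$.

\begin{lem}\label{point}
Let $X,Y>0$ and $M=Y+1/Y$. There is a $c_*>0$ such that $|\epsilon|\le c_*M^{-7}$ implies
\[
\bigl(F(X)-F(Y)+(s+1)\epsilon\bigr)(X-Y-\epsilon)\le CM^{11}\epsilon^2(|Y-1|+|\epsilon|)^2 .
\]
\end{lem}

\begin{proof}
Take $c_*\le\frac12$, so that $|\epsilon|\le Y/2$. Put $z=X-Y-\epsilon$ and $f=F(Y+\epsilon)-F(Y)-F'(1)\epsilon$. By the mean value theorem,
\[
|f|\le CM^3|\epsilon|,\qquad|f|\le CM^4|\epsilon|(|Y-1|+|\epsilon|).
\]
Since $-F'\ge c_0M^{-3}$ on $(0,3Y]$ for some $c_0>0$, the left side in the lemma satisfies
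\[
(F(X)-F(Y+\epsilon))z+fz\le-c_0M^{-3}|z|\min(|z|,M^{-1})+|f||z| .
\]
If $c_*$ is small, then $|f|\le c_0M^{-4}$. The last expression is then nonpositive for $|z|\ge M^{-1}$, and at most $M^3f^2/(4c_0)$ otherwise.
\end{proof}

The harmonic chain started from zero is $Z^0(t)=\sigma\int_0^tq_{t-\tau}*dB(\tau)$.

\begin{thm}\label{lattice}
Let $0<s\le1$ and $\beta>0$. The lattice solution satisfies
\begin{equation}\label{latt}
\|u_i(t)-Z_i^0(t)\|_2\le Cr(L(t)),\qquad i\in\Z,\ t\ge0 .
\end{equation}
The finite dimensional distributions of $(x_0(Tt),J(Tt))/a_T$ converge to those of $(W^0(t),W^0(t))$, where $W^0$ is centered Gaussian with
\[
\E W^0(t)W^0(t')=\frac\Lambda2\bigl[(t+t')^{2H}-|t-t'|^{2H}\bigr].
\]
Both $\Var x_0(T)$ and $\Var J(T)$ are asymptotic to $2^{-1/(1+s)}$ times their equilibrium values.
\end{thm}

\begin{proof}
Use the coupling of Proposition \ref{couple}, and let primes refer to the equilibrium solution. Put
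\[
h(t)=-q_t*u'(0),\qquad w=u-u'-h .
\]
Applying (\ref{duh}) to $u'$ gives $u(t)-Z^0(t)=w(t)+\int_0^tq_{t-\tau}*R'(\tau)\,d\tau$. By Lemma \ref{rep} and shift invariance, (\ref{latt}) will follow once we show $\|w_0(t)\|_2\le Cr(L(t))$.

Let $\epsilon_k=(h_k(t)-h_0(t))/k$. The transform of $\varphi=q_t(\cdot-1)-q_t$ is at most $CL(t)^{-1}\min(1,L(t)|\xi|)$ in modulus, by (\ref{symbol}). Lemma \ref{rep} therefore bounds $\|\epsilon_1\|_p$, and the triangle inequality gives the same bound for $\|\epsilon_k\|_p$. Also, $k\epsilon_k$ is an average of the variables $k-D_k'(j)$ at time zero, to which (\ref{lin}) applies. Thus for every $p$,
\begin{equation}\label{eps}
\|\epsilon_k\|_p\le C\min(\delta(t),k^{-1/2}),\qquad\delta(t)=\frac{v(L(t))}{L(t)}\le C(1+t)^{-1/4}.
\end{equation}

The noise cancels in $w$. We have $w(0)=0$ and $\dot w_i=\sum_k[f_k(i-k)-f_k(i)]$, where
\[
f_k(i)=F(D_k(i))-F(D_k'(i))+c_k(h_{i+k}-h_i).
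\]
This series converges absolutely in $L_2$, locally uniformly in $t$, and the variables $w_i$, $f_k(i)$ are jointly shift invariant. With $X=D_k(0)/k$ and $Y=D'_k(0)/k$, we obtain
\begin{align*}
\frac12\frac d{dt}\E w_0^2&=\sum_k\E f_k(0)(w_k-w_0)\\
&=\sum_kk^{-s}\,\E\bigl(F(X)-F(Y)+(s+1)\epsilon_k\bigr)(X-Y-\epsilon_k).
\end{align*}

Let $M=Y+1/Y$, which has bounded moments of all orders by Lemma \ref{mom}. On the event $\{|\epsilon_k|\le c_*M^{-7}\}$ we use Lemma \ref{point}. By H\"older's inequality, (\ref{lin}) and (\ref{eps}), this event contributes at most $C\delta(t)^2/k$ to the $k$th expectation. The complementary event has probability at most $C_m\min(\delta(t),k^{-1/2})^m$ for every $m$. The integrand has $L_2$ norm at most $C(1+t)^C$, by Lemma \ref{crude} and Jensen's inequality. So the complement contributes at most $Ck^{-2}(1+t)^{-2}$. Since $\sum_kk^{-s-1}<\infty$,
\[
\E w_0(t)^2\le C+C\int_1^{L(t)}\frac{v(\ell)^2}{\ell^2}\,d\nu(\ell)\le Cr(L(t))^2,
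\]
with $\nu$ as in the proof of Lemma \ref{rep}. This proves (\ref{latt}).

Let $V(t)=\E Z_0(t)^2$. By Plancherel's identity,
\[
\E Z_0^0(t)Z_0^0(t')=\tfrac12[V(t+t')-V(|t-t'|)].
\]
We saw in the proof of Theorem \ref{clt} that $V(Tt)/a_T^2\to\Lambda t^{2H}$. Together with (\ref{latt}), this proves the claims about $x_0$. Lemma \ref{fixed}(ii) then gives the variance of $J$.

It remains to invert. Fix $t$ and $K$. For $|m|\le Ka_T$, (\ref{latt}) and Theorem \ref{main} give
\[
\|u_m(Tt)-u_0(Tt)\|_2\le Cr(L(Tt))+Cv(|m|+1)=o(a_T),
\]
since $Z^0_m-Z^0_0$ has smaller variance than $Z_m-Z_0$ at the same time. Apply this on a finite grid of labels with spacing about $\eta a_T$. As $x_m$ is monotone in $m$, between two grid points $u_m$ lies within $\eta a_T+1$ of the range of its two grid values. Since $\eta>0$ is arbitrary,
\[
a_T^{-1}\max_{|m|\le Ka_T}|u_m(Tt)-u_0(Tt)|\to0
\]
in probability. Lemma \ref{verv}, with $E=\{Tt\}$, $A=0$ and $M$ a large multiple of $a_T$, now shows that $(J(Tt)-x_0(Tt))/a_T\to0$ in probability.
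\end{proof}

\begin{rem}
For the lattice start we have proved convergence of the finite dimensional distributions, but not tightness. For $s=0$ our results are confined to equilibrium and to $\beta>1$, because the proofs use a second moment of $1/g_0$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{arratia} R. Arratia, The motion of a tagged particle in the simple symmetric exclusion system on $\Z$, Ann. Probab. 11 (1983), 362--373.

\bibitem{bey} P. Bourgade, L. Erd\H{o}s and H.-T. Yau, Universality of general $\beta$-ensembles, Duke Math. J. 163 (2014), 1127--1190.

\bibitem{boursier} J. Boursier, Optimal local laws and CLT for the circular Riesz gas, arXiv:2112.05881.

\bibitem{bl} H. J. Brascamp and E. H. Lieb, On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation, J. Funct. Anal. 22 (1976), 366--389.

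\bibitem{dkm} R. Dandekar, P. L. Krapivsky and K. Mallick, Dynamical fluctuations in the Riesz gas, Phys. Rev. E 107 (2023), 044129.

\bibitem{fs} T. Funaki and H. Spohn, Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model, Comm. Math. Phys. 185 (1997), 1--36.

\bibitem{harris} T. E. Harris, Diffusion with ``collisions'' between particles, J. Appl. Probab. 2 (1965), 323--338.

\bibitem{kz} J. Kuelbs and J. Zinn, Empirical quantile CLTs for time dependent data, arXiv preprint, 2011.

\bibitem{os} H. Osada and K. Suzuki, The singular Gaussian scaling limit for a tagged particle in the infinite-dimensional Dyson model at $\beta=2$, arXiv:2611.08365.

\bibitem{ps} M. Peligrad and S. Sethuraman, On fractional Brownian motion limits in one dimensional nearest-neighbor symmetric simple exclusion, ALEA 4 (2008), 245--255.

\bibitem{spohn} H. Spohn, Tracer dynamics in Dyson's model of interacting Brownian particles, J. Stat. Phys. 47 (1987), 669--679.

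\bibitem{tls} L. Touzo, P. Le Doussal and G. Schehr, Spatio-temporal fluctuations in the passive and active Riesz gas on the circle, arXiv preprint, 2024.

\bibitem{tsai} L.-C. Tsai, Infinite dimensional stochastic differential equations for Dyson's model, Probab. Theory Related Fields 166 (2016), 801--850.

\bibitem{vervaat} W. Vervaat, Functional central limit theorems for processes with positive drift and their inverses, Z. Wahrsch. Verw.\ Gebiete 23 (1972), 245--253.

\bibitem{whitt} W. Whitt, Uniform conditional variability ordering of probability distributions, J. Appl. Probab. 22 (1985), 619--633.

\end{thebibliography}

\end{document}
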